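\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,tikz-cd,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\newtheorem{rem}[defi]{Remark}
\newtheorem{notation}[defi]{Notation}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\sph}{\mathbb{S}}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\KK}{\mathsf{KK}}
\newcommand{\THH}{\mathsf{THH}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\coTHH}{\mathsf{coTHH}}
\newcommand{\coTC}{\mathsf{coTC}}
\newcommand{\coK}{\mathsf{coK}}
\newcommand{\Perf}{\mathsf{Perf}}
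\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Fil}{\mathsf{Fil}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Nat}{\mathsf{Nat}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\CycSp}{\mathsf{CycSp}}
\newcommand{\Db}{\mathsf{D}^b}
\newcommand{\gr}{\mathsf{gr}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\rad}{\mathsf{rad}}
\DeclareMathOperator*{\colim}{colim}

\title{Spanier--Whitehead duality for algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Koszul duality becomes Spanier--Whitehead duality in noncommutative motives. The $K$-homology of the Koszul dual of a smooth algebra is the continuous $K$-theory of the completion of that algebra. In particular, Waldhausen's $A$-theory of a simply connected finite complex $X$ is the $K$-homology of the ring spectrum $DX$. Over a perfect field we remove smoothness: the $K$-theory of a connective algebra of finite type is the $K$-homology of its bounded derived category. For coalgebras Koszul dual to smooth connective algebras, we obtain a cyclotomic structure on topological coHochschild homology, a trace map into it, and a Dundas--Goodwillie--McCarthy theorem.
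\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}
A simply connected finite complex $X$ determines two Koszul dual ring spectra, the spherical group ring $\sph[\Omega X]$ and the Spanier--Whitehead dual $DX$ of $\Sigma^\infty_+X$. Their topological Hochschild homology spectra are dual \cite{Kuhn, Campbell, Malkiewich}:
\[
\THH(\sph[\Omega X])\simeq \Sigma^\infty_+\mathcal{L}X\simeq \THH(DX)^\vee .
\]
Hess and Shipley identified the middle term with the topological coHochschild homology of the coalgebra $\Sigma^\infty_+X$ \cite{HS}. Bay{\i}nd{\i}r and P\'eroux then showed that the second equivalence is an instance of a general one,
\begin{equation}\label{eq BP}
\coTHH(C)\simeq \THH(C^\vee)^\vee .
\end{equation}
It holds for dualizable coalgebras over any commutative ring spectrum, and for connective or coconnective coalgebras of finite type over a Noetherian ring of finite global dimension \cite[Theorems 1.2 and 1.3]{BP}.

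Much of the interest of $\THH$ comes from algebraic $K$-theory, and $\K(\sph[\Omega X])$ is Waldhausen's $\mathrm{A}(X)$. One would therefore like to know whether the duality comes from $K$-theory. Blumberg and Mandell record a conjecture of R.~Cohen that $\mathrm{A}(X)$ and $\K(DX)$ are dual over $\K(\sph)$ \cite{BM}. A pairing $\K(C^\vee)\wedge\coTHH(C)\to\sph$ is constructed in \cite[Remark 4.4]{BP}.

There is a basic obstacle. Over a field $k$, the spectrum $\K(C^*(X;k))$ is just $\K(k)$, and so it cannot see $\K(k[\Omega X])$; see Remark \ref{rem naive}. We show that the duality does hold if one dualizes before passing to spectra.

\subsection*{A duality relationship in $K$-theory}
Let $R$ be a commutative ring spectrum, and let $U$ be the universal finitary localizing invariant of $R$-linear stable $\infty$-categories \cite{BGT1}. It takes values in the $\infty$-category $\Mot_R$ of noncommutative motives. We write
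\[
\KK_R(\C,\D)=\Hom_{\Mot_R}(U\C,U\D),
\]
and we let an algebra stand for its category of perfect modules. Then $\KK_R(R,\D)$ is the $K$-theory of $\D$. The spectrum $\KK_R(\C,R)$ is called the \emph{$K$-homology} of $\C$.

\begin{thm}[Corollary \ref{cor spaces}]\label{thm intro spaces}
Let $X$ be a simply connected finite complex. The Koszul pairing induces an equivalence
\[
\mathrm{A}(X)\simeq \KK_\sph(DX,\sph),
\]
and more generally $\K(E[\Omega X])\simeq\KK_\sph(DX,E)$ for every connective ring spectrum $E$.
\end{thm}

There is also a version for finite fundamental groups. Both follow from a duality that goes in two directions and needs no connectivity. A map of algebras $A\to A_0$ with fiber $I$ has an \emph{adic tower} of algebras $A_n=A/I^{n+1}$, which we construct in Section \ref{sec tower}.

\begin{thm}[Theorem \ref{thm K}]\label{thm intro main}
Let $A$ be a smooth $R$-algebra, let $A\to A_0$ be a map to a proper $R$-algebra, and let $B=\End_A(A_0)$ be the Koszul dual. For every $R$-linear stable $\infty$-category $\D$ there are equivalences
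\[
\KK_R(B,\D)\simeq\lim_n \K(A_n\ot\D),\qquad
\K(B\ot\D)\simeq\colim_n\KK_R(A_n,\D).
\]
Moreover, $\Nat(\K(B\ot-),G)\simeq\lim_nG(A_n)$ for every finitary localizing invariant $G$ with values in spectra.
\end{thm}

The same duality holds for every symmetric monoidal invariant that preserves sequential colimits; see Theorem \ref{thm monoidal}. Taking $\THH$ as the invariant gives back the duality with the free loop space.

\subsection*{Algebras of finite type}
Our second main result is a $K$-theoretic counterpart of the finite type case of \eqref{eq BP}. Write $\Db(A)$ for the category of $A$-modules whose total homotopy is finite dimensional.

\begin{thm}[Theorem \ref{thm finite type}]\label{thm intro finite type}
Let $k$ be a perfect field and let $A$ be a connective $k$-algebra such that each $\pi_iA$ is finite dimensional. Then
\[
\K(A)\simeq\KK_k(\Db(A),k).
\]
\end{thm}

This applies to every finite dimensional algebra $A$. By d\'evissage, the $K$-theory of $\Db(A)$ depends only on the semisimple quotient of $A$. The theorem says that its $K$-homology retains all of $\K(A)$. It also gives $\K(k[\Omega X])\simeq\KK_k(C^*(X;k),k)$ for every simply connected space $X$ of finite type.

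\subsection*{Trace methods for coalgebras}
For a dualizable coalgebra $C$ in spectra we set
\[
\coK(C)=\KK_\sph(C^\vee,\sph),\qquad \coTC(C)=\Hom_{\CycSp}(\THH(C^\vee),\sph).
\]
By \eqref{eq BP}, these come with trace maps $\coK(C)\to\coTC(C)\to\coTHH(C)$.

\begin{thm}[Theorem \ref{thm coalgebras}]\label{thm intro coalgebras}
Let $C$ be the Koszul dual coalgebra of a smooth connective augmented ring spectrum, for instance $C=\Sigma^\infty_+X$ for a connected finite complex $X$. Then $\coTHH(C)$ is a cyclotomic spectrum, namely the dual of $\THH(C^\vee)$ in cyclotomic spectra, and
\[
\coK(C)\simeq\K(\sph)\times_{\TC(\sph)}\coTC(C).
\]
Furthermore, $\coTHH(C)$ is the spectrum of natural transformations $\K(C^\vee\ot-)\to\THH$.
\end{thm}

For simply connected $X$, the trace maps are the usual ones $\mathrm{A}(X)\to\TC(X)\to\Sigma^\infty_+\mathcal{L}X$.

\subsection*{Relation to earlier work}
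The closest work is that of Efimov \cite{Ef1, Ef2}. He proves that $\Mot_R$ is rigid, and he computes maps out of a motive by presenting a category as a colimit along trace-class functors. The formal argument of Section \ref{sec monoidal} is his method. His results on adic completions of commutative rings, and on the motive of the affine line and $\mathsf{TR}$, are close to the commutative cases of Theorem \ref{thm intro main}. What we add is that the adic tower of an arbitrary smooth algebra gives such a presentation of the Koszul dual (Theorem \ref{thm categorical}), together with the extension beyond the smooth case. To our knowledge, Theorems \ref{thm intro spaces} and \ref{thm intro finite type} are new.

For augmented algebras, the adic tower is the homotopy completion tower of Harper and Hess \cite{HH}; see also \cite{GKRW}. Section \ref{sec finite type} uses Auslander's construction \cite{Aus}, which was developed for derived categories in \cite{Ef0, Orlov, RS}. For simply connected $X$, an equivariant form of the duality between $\THH(DX)$ and $\mathcal{L}X$ is due to Malkiewich \cite{Malkiewich}. Traces for coalgebras, defined through categories of comodules, are studied in \cite{KP, Huang}.

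We do not decide whether Cohen's conjecture holds over the sphere in its literal form, as a statement about $\K(\sph)$-modules. Theorem \ref{thm intro spaces} is the statement obtained by replacing $\K(\sph)$-modules with motives.

\subsection*{Outline}
In Section \ref{sec tower} we construct the adic tower and prove a nilpotence statement for it. Section \ref{sec categories} turns this into a duality of categories, and Section \ref{sec monoidal} transports the duality along monoidal invariants. We prove Theorems \ref{thm intro spaces} and \ref{thm intro main} in Section \ref{sec K}, Theorem \ref{thm intro finite type} in Section \ref{sec finite type}, and Theorem \ref{thm intro coalgebras} in Section \ref{sec coalgebras}. The last two sections are independent of each other.

\begin{notation}\label{notation}
We use the language of \cite{HA} and fix a commutative ring spectrum $R$.
\begin{enumerate}
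\item Unadorned tensor products are over $R$, and algebras are $\mathbb{E}_1$-algebras in $\Mod_R$. An algebra is \emph{proper} if it is a perfect $R$-module. An algebra $A$ is \emph{smooth} if it lies in the thick subcategory of $A$-bimodules generated by $A\ot A$.
\item We write $\Hom$ for mapping spectra, $[-,-]$ for internal homs, $\I$ for monoidal units, and $X^\vee=[X,\I]$.
\item We denote by $\Cat_R$ the closed symmetric monoidal $\infty$-category of small idempotent complete stable $R$-linear $\infty$-categories, and by $\Fun_R$ its internal hom. Filtered colimits in $\Cat_R$ are computed in $\infty$-categories. The category $\C\ot\D$ is generated as a thick subcategory by the objects $c\ot d$, and $\Hom(c\ot d,c'\ot d')\simeq\Hom(c,c')\ot\Hom(d,d')$.
\item We denote by $\Perf(A)$ the perfect right $A$-modules. For a functor $F$ on $\Cat_R$ we abbreviate $F(\Perf(A))$ to $F(A)$, and we write $A\ot\D$ for $\Perf(A)\ot\D$.
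\item We put $\Rep_A(\D)=\Fun_R(\Perf(A),\D)$. By Morita theory \cite[Section 4.8.4]{HA}, this is the category of left $A$-modules in $\mathsf{Ind}(\D)$ whose underlying object lies in $\D$. For $\D=\Perf(R)$ we write $\Rep_A$.
\item Algebraic $K$-theory is always nonconnective.
\end{enumerate}
\end{notation}

\section{The Adic Tower of a Map of Algebras}\label{sec tower}

This section needs no finiteness hypothesis. For an $A$-bimodule $I$, we write $I^n$ for its $n$-fold tensor power over $A$.

\begin{thm}\label{thm tower}
Let $f\colon A\to A_0$ be a map of algebras with fiber $I$. Then $f$ extends to a tower of algebras $A\to\cdots\to A_2\to A_1\to A_0$ with the following properties.
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{tower layers} As $A$-bimodules, the fiber of $A\to A_n$ is $I^{n+1}$, and the fiber of $A_n\to A_{n-1}$ is $I^n\ot_AA_0$.
\item\label{tower null} Fix $n$. For $m\geq n$, let $J_m$ be the fiber of the multiplication $A_m\ot_AA_n\to A_n$. If $m'\geq m+n+1$, then $J_{m'}\to J_m$ is null as a map of $(A_{m'},A_n)$-bimodules.
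\end{enumerate}
\end{thm}

The important point in \ref{tower null} is that the nullhomotopy is linear over $A_{m'}$, and not only over $A$. We prove the theorem at the end of the section, by keeping track of a filtration.

\subsection{Filtered Modules}
Let $\Fil$ be the $\infty$-category of sequences of $R$-modules $X=(\cdots\to F^1X\to F^0X)$, with the Day convolution product. Let $\gr^iX$ be the cofiber of $F^{i+1}X\to F^iX$. The functors $F^0$ and $\gr^0$ are symmetric monoidal, and they preserve limits and colimits. For an $R$-module $M$, let $M(i)$ be the sequence that is $M$ in filtrations $\leq i$ and zero above. Then
\[
\Hom(M(i),X)\simeq\Hom(M,F^iX),\qquad M(i)\ot N(j)\simeq(M\ot N)(i+j).
\]

Let $\Fil_{\leq n}$ consist of the $X$ with $F^jX=0$ for $j>n$. Let $\Fil_{>n}$ consist of the $X$ with $\gr^jX=0$ for $j\leq n$. These subcategories are generated under colimits by the $M(i)$ with $i\leq n$ and with $i>n$ respectively. It follows that:
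\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\Fil_{\leq m}\ot\Fil_{\leq n}\subseteq\Fil_{\leq m+n}$, and $\Fil_{>n}$ is a tensor ideal;
\item\label{F2} $\Hom(X,Y)=0$ for $X$ in $\Fil_{>n}$ and $Y$ in $\Fil_{\leq n}$.
\end{enumerate}

Every $X$ sits in a cofiber sequence $X_{>n}\to X\to q_nX$, where $F^j(X_{>n})=F^{\max(j,n+1)}X$. Thus $q_n$ is the localization onto $\Fil_{\leq n}$, and it preserves colimits as an endofunctor of $\Fil$. Its kernel is a tensor ideal, so it carries algebras to algebras and modules to modules.

\subsection{The Adic Filtration}

\begin{lem}\label{lem filtration}
For every map of algebras $f\colon A\to A_0$ there is an algebra $\bA$ in $\Fil$ such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item the map $F^0\bA\to\gr^0\bA$ is $f$;
\item the multiplication $F^i\bA\ot_{F^0\bA}F^1\bA\to F^{i+1}\bA$ is an equivalence for all $i$;
\item $q_m\bA\ot_{\bA}q_n\bA$ lies in $\Fil_{\leq m+n+1}$ for all $m$ and $n$.
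\end{enumerate}
\end{lem}

\begin{proof}
Consider the functors
\[
\Alg(\Fil)\xrightarrow{\ G\ }\Fun(\Delta^1,\Alg(\Mod_R))\xrightarrow{\ u\ }\Mod_R\times\Mod_R,
\]
where $G(\bA)$ is the map $F^0\bA\to\gr^0\bA$, and $u(f)$ is the pair formed by the fiber and the source of $f$. Both preserve limits and sifted colimits, so both have left adjoints. Let $L$ be the left adjoint of $G$, and put $\bA=L(f)$. We interpret (a) as saying that the unit $f\to GL(f)$ is an equivalence.

The functor $u$ is conservative, hence monadic. So every $f$ is a geometric realization of free objects. All the constructions in (a), (b) and (c) commute with sifted colimits in $f$, and $\Fil_{\leq m+n+1}$ is closed under colimits. We may therefore assume that $f$ is free on a pair $(V,W)$.

In this case $f$ is the projection of tensor algebras $T(V\oplus W)\to T(W)$. Since $uG(\bA)=(F^1\bA,F^0\bA)$, we have $L(f)=T(Z)$ with $Z=V(1)\oplus W(0)$. Thus $F^i\bA$ is the sum of the words in $V$ and $W$ that contain $V$ at least $i$ times. This proves (a).

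Cutting a word at its last $V$ gives $F^1\bA\simeq A\ot V\ot T(W)$ as left $A$-modules. It also gives $F^{i+1}\bA\simeq F^i\bA\ot V\ot T(W)$. This proves (b).

Finally, the cofiber sequence of bimodules $\bA\ot Z\ot\bA\to\bA\ot\bA\to\bA$ of a tensor algebra yields a cofiber sequence
\[
q_m\bA\ot Z\ot q_n\bA\longrightarrow q_m\bA\ot q_n\bA\longrightarrow q_m\bA\ot_\bA q_n\bA .
\]
As $Z$ lies in $\Fil_{\leq1}$, we obtain (c) from \ref{F1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tower}]
Take $\bA$ as in Lemma \ref{lem filtration} and put $A_n=F^0q_n\bA$. By (a) and (b) we have $F^i\bA\simeq I^i$, and the map $F^{i+1}\bA\to F^i\bA$ is $I^i\ot_A(I\to A)$. This gives \ref{tower layers}.

For \ref{tower null}, let $\bJ_m$ be the fiber of $q_m\bA\ot_\bA q_n\bA\to q_n\bA$. It lies in $\Fil_{\leq m+n+1}$ by (c). The unit $\bA\to q_m\bA$ induces a section of this map in $\Fil$, so that
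\[
\bJ_m\simeq\Sigma\,\bA_{>m}\ot_\bA q_n\bA .
\]
This object lies in $\Fil_{>m}$ by \ref{F1}.

Now let $m'\geq m+n+1$. By the bar resolution, the spectrum of $(q_{m'}\bA,q_n\bA)$-bimodule maps $\bJ_{m'}\to\bJ_m$ is the totalization of the spectra
\[
\Hom_{\Fil}\big((q_{m'}\bA)^{\ot s}\ot\bJ_{m'}\ot(q_n\bA)^{\ot s},\ \bJ_m\big),\qquad s\geq0 .
\]
Each source lies in $\Fil_{>m+n+1}$, so these spectra vanish by \ref{F2}. Hence $\bJ_{m'}\to\bJ_m$ is null as a map of bimodules. Applying the symmetric monoidal, colimit preserving functor $F^0$ gives \ref{tower null}.
\end{proof}

\section{Duality Between Koszul Dual Categories}\label{sec categories}

In this section and the next, $A$ is a smooth algebra, $A\to A_0$ is a map to a proper algebra, and $(A_n)$ is its adic tower. Let $\T\subseteq\Rep_A$ be the thick subcategory generated by $A_0$. Then $\T\simeq\Perf(B)$ for $B=\End_A(A_0)$. The \emph{Koszul pairing} is the functor
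\[
\Perf(A)\ot\T\longrightarrow\Perf(R),\qquad P\ot M\longmapsto P\ot_AM .
\]
We show that the functor $\T\ot-$ is corepresented by the adic tower.

\begin{thm}\label{thm categorical}
For every $\D$ in $\Cat_R$, the functors
\[
\T\ot\D\longrightarrow\Rep_A(\D)\longleftarrow\colim_n\Rep_{A_n}(\D)
\]
are fully faithful and have the same essential image.
\end{thm}

The proof uses two lemmas.

\begin{lem}\label{lem fully faithful}
The functor $\colim_n\Rep_{A_n}(\D)\to\Rep_A(\D)$ is fully faithful.
\end{lem}

\begin{proof}
Let $M$ and $N$ be in $\Rep_{A_n}(\D)$. For $m\geq n$ there is a fiber sequence of $A_m$-modules
\[
J_m\ot_{A_n}M\longrightarrow A_m\ot_AM\longrightarrow M .
\]
Mapping it into $N$ gives fiber sequences, compatible as $m$ varies,
\[
\Hom_{A_m}(M,N)\longrightarrow\Hom_A(M,N)\longrightarrow\Hom_{A_m}(J_m\ot_{A_n}M,N).
\]
On the third term, the transition from $m$ to $m'$ restricts scalars to $A_{m'}$ and then precomposes with the map induced by $J_{m'}\to J_m$. It is null for large $m'$ by Theorem \ref{thm tower}\ref{tower null}. Therefore the first map becomes an equivalence in the colimit over $m$.
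\end{proof}

\begin{lem}\label{lem smooth}
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{smooth thick} Let $N$ be an $A$-bimodule and let $M$ be in $\Rep_A(\D)$. Then $N\ot_AM$ lies in the thick subcategory of left $A$-modules generated by $N\ot M$, on which $A$ acts through $N$ alone.
\item\label{smooth perfect} Every object of $\Rep_A$ is a perfect $A$-module.
\item\label{smooth tower} Each $A_n$ lies in $\T$ as a left $A$-module.
\end{enumerate}
\end{lem}

\begin{proof}
The exact functor $P\mapsto N\ot_AP\ot_AM$ on bimodules sends $A\ot A$ to $N\ot M$, and sends $A$ to $N\ot_AM$. So \ref{smooth thick} follows from smoothness. Taking $N=A$ gives \ref{smooth perfect}.

If $M$ lies in $\T$, then it is perfect over $R$, so $A_0\ot M$ lies in $\T$. By \ref{smooth thick}, so does $A_0\ot_AM$. The fiber sequence $I\ot_AM\to M\to A_0\ot_AM$ now shows that $I\ot_A-$ preserves $\T$. Hence every $I^i\ot_AA_0$ lies in $\T$, and \ref{smooth tower} follows from Theorem \ref{thm tower}\ref{tower layers}.
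\end{proof}

\begin{proof}[Proof of Theorem \ref{thm categorical}]
For $M,M'$ in $\T$ and $D,D'$ in $\D$ we have
\begin{align*}
\Hom_A(M\ot D,M'\ot D')&\simeq\Hom_A\big(M,M'\ot\Hom_\D(D,D')\big)\\
&\simeq\Hom_A(M,M')\ot\Hom_\D(D,D').
\end{align*}
The first equivalence holds because $M'$ is perfect over $R$, and the second because $M$ is perfect over $A$. So the left hand functor is fully faithful. Its essential image is the thick subcategory generated by the objects $A_0\ot D$.

The right hand functor is fully faithful by Lemma \ref{lem fully faithful}, so its essential image is thick. It contains each $A_0\ot D$, since $A_0$ is proper.

Conversely, let $M$ be in $\Rep_{A_n}(\D)$. The unit and the action exhibit $M$ as an $A$-linear retract of $A_n\ot_AM$. By Lemma \ref{lem smooth}\ref{smooth thick}, it therefore lies in the thick subcategory generated by $A_n\ot M$. This last object comes from $\T\ot\D$ by Lemma \ref{lem smooth}\ref{smooth tower}.
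\end{proof}

Put $\T_n=\Rep_{A_n}$. The second part of the next result says that the transition functors of the adic tower are eventually of trace class.

\begin{cor}\label{cor trace class}
There is an equivalence $\colim_n\T_n\simeq\T$. Moreover, for every $n$ there are $m\geq n$ and an object $c$ of $\Perf(A_n)\ot\T_m$ whose image in $\Fun_R(\Perf(A_m),\Perf(A_n))$ is extension of scalars.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{thm categorical} for $\D=\Perf(R)$. Combining it with the theorem for general $\D$, we find that the canonical functor
\[
\colim_m\,(\D\ot\T_m)\longrightarrow\colim_m\Rep_{A_m}(\D)
\]
is an equivalence. Take $\D=\Perf(A_n)$. The identity functor is an object of $\Rep_{A_n}(\D)$, and its image in $\Rep_{A_m}(\D)$ is extension of scalars. In the colimit it is equivalent to the image of an object of some $\D\ot\T_m$. After increasing $m$, this equivalence holds in $\Rep_{A_m}(\D)$.
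\end{proof}

\begin{rem}\label{rem general module}
Every Koszul dual of $A$ with respect to a proper module is covered, up to Morita equivalence. Given $M$ in $\Rep_A$, take $A_0=\End_R(M)$. Then $A_0\simeq M\ot M^\vee$ lies in the thick subcategory generated by $M$, and $M$ lies in $\T$ by Corollary \ref{cor trace class}. Hence $\T\simeq\Perf(\End_A(M))$.
\end{rem}

\section{Duality for Monoidal Invariants}\label{sec monoidal}

Let $\V$ be a stable presentably symmetric monoidal $\infty$-category, and let $F\colon\Cat_R\to\V$ be a symmetric monoidal functor that preserves sequential colimits. Write $\C^*=\Fun_R(\C,\Perf(R))$. For $V$ in $\V$, the evaluation $\C^*\ot\C\to\Perf(R)$ induces maps
\begin{equation}\label{eq alpha beta}
\alpha_\C\colon F(\C)\ot V\longrightarrow[F(\C^*),V],\qquad
\beta_\C\colon F(\C^*)\ot V\longrightarrow[F(\C),V].
\end{equation}
They are natural in $\C$ and $V$, and compatible with symmetric monoidal colimit preserving functors out of $\V$.

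\begin{thm}\label{thm monoidal}
For every $V$ in $\V$, the maps \eqref{eq alpha beta} induce equivalences
\[
\lim_n\big(F(A_n)\ot V\big)\simeq[F(B),V],\qquad
F(B)\ot V\simeq\colim_n\,[F(A_n),V].
\]
The resulting map $F(A)\ot V\to[F(B),V]$ is adjoint to the Koszul pairing.
\end{thm}

We first record a standard criterion.

\begin{lem}\label{lem pro}
Let $x_n\colon X_n\to Y_n$ be a map of towers in $\V$. Suppose that for every $n$ there are $m\geq n$ and a map $d\colon Y_m\to X_n$ such that $dx_m$ and $x_nd$ are homotopic to the transition maps. Then $\lim x_n$ is an equivalence. The dual statement holds for sequential colimits.
\end{lem}

\begin{proof}
Let $Z_n$ be the fiber of $x_n$. The first homotopy shows that $Z_m\to Z_n\to X_n$ is null, so $Z_m\to Z_n$ factors through $\Omega Y_n$. The second shows that $\Omega Y_m\to Z_m\to Z_n$ is null. Choose $m'$ for $m$ in the way that $m$ was chosen for $n$. Then $Z_{m'}\to Z_m$ factors through $\Omega Y_m$, so $Z_{m'}\to Z_n$ is null. Hence $\lim Z_n=0$. The proof for colimits is dual.
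\end{proof}

\begin{proof}[Proof of Theorem \ref{thm monoidal}]
Fix $n$, and choose $m$ and $c$ as in Corollary \ref{cor trace class}. Regard $c$ as a functor $\Perf(R)\to\Perf(A_n)\ot\T_m$, and write $e_n$ for the evaluation on $\T_n\ot\Perf(A_n)$. By the choice of $c$, the composite
\begin{equation}\label{eq triangle 1}
\Perf(A_m)\xrightarrow{c\ot1}\Perf(A_n)\ot\T_m\ot\Perf(A_m)\xrightarrow{1\ot e_m}\Perf(A_n)
\end{equation}
is extension of scalars, which we denote by $p$. We claim that
\begin{equation}\label{eq triangle 2}
\T_n\xrightarrow{1\ot c}\T_n\ot\Perf(A_n)\ot\T_m\xrightarrow{e_n\ot1}\T_m
\end{equation}
is restriction of scalars. Since $\T_m=\Perf(A_m)^*$, it suffices to compare the adjoint functors $\T_n\ot\Perf(A_m)\to\Perf(R)$. Both are $e_n\circ(1\ot p)$, by \eqref{eq triangle 1}.

Put $P_n=F(A_n)$ and $T_n=F(\T_n)$. Applying $F$ to $c$ gives a map $\I\to P_n\ot T_m$. Using it together with the evaluation maps in $\V$, we define
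\begin{gather*}
d\colon[T_m,V]\longrightarrow P_n\ot T_m\ot[T_m,V]\longrightarrow P_n\ot V,\\
d'\colon[P_n,V]\longrightarrow T_m\ot P_n\ot[P_n,V]\longrightarrow T_m\ot V .
\end{gather*}
Write $\alpha_n$ and $\beta_n$ for the maps \eqref{eq alpha beta} of $\Perf(A_n)$. By \eqref{eq triangle 1}, the composites $d\alpha_m$ and $\beta_md'$ are the transition maps. By \eqref{eq triangle 2}, so are $\alpha_nd$ and $d'\beta_n$. Lemma \ref{lem pro} gives
\[
\lim_n\,(P_n\ot V)\simeq\lim_n\,[T_n,V],\qquad \colim_n\,(T_n\ot V)\simeq\colim_n\,[P_n,V].
\]
Now $\colim T_n\simeq F(\T)=F(B)$ by Corollary \ref{cor trace class}, which proves the two equivalences. The last statement is the naturality of $\alpha$ for the functors $\Perf(A)\to\Perf(A_n)$.
\end{proof}

\section{Applications to Algebraic \texorpdfstring{$K$}{K}-Theory}\label{sec K}

A \emph{finitary localizing invariant} is a functor from $\Cat_R$ to a stable presentable $\infty$-category that preserves filtered colimits and sends exact sequences to cofiber sequences. We use the following facts. They are proved in \cite{BGT1, BGT2} for $R=\sph$; for a general base see \cite[Section 5]{HSS} and \cite{Ef2}.
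\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} There is a stable presentably symmetric monoidal $\infty$-category $\Mot_R$ and a symmetric monoidal finitary localizing invariant $U\colon\Cat_R\to\Mot_R$. Composition with $U$ identifies colimit preserving functors out of $\Mot_R$ with finitary localizing invariants. The same holds for symmetric monoidal functors.
\item\label{M2} The unit of $\Mot_R$ is compact, and $\Hom(\I,U\D)\simeq\K(\D)$.
\end{enumerate}
We also use Waldhausen's connectivity estimate \cite{Wal}, in the form of \cite[Lemma 2.4]{LT}.
\begin{enumerate}[label=(M\arabic*),start=3]
\item\label{M3} If a map of connective ring spectra has $n$-connective fiber, with $n\geq1$, then the induced map on $K$-theory has $(n+1)$-connective fiber.
\end{enumerate}

\begin{thm}\label{thm K}
Let $A$ be a smooth algebra, let $A\to A_0$ be a map to a proper algebra, and let $B=\End_A(A_0)$. For every $\D$ in $\Cat_R$ and every finitary localizing invariant $G\colon\Cat_R\to\Sp$, there are natural equivalences:
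\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{K homology} $\KK_R(B,\D)\simeq\lim_n\K(A_n\ot\D)$;
\item\label{K theory} $\K(B\ot\D)\simeq\colim_n\KK_R(A_n,\D)$;
\item\label{K nat} $\Nat(\K(B\ot-),G)\simeq\lim_nG(A_n)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm monoidal} with $F=U$ and $V=U\D$, and then apply $\Hom(\I,-)$. By \ref{M2} this functor preserves limits and colimits, so we obtain \ref{K homology} and \ref{K theory}.

For \ref{K nat}, let $\overline G\colon\Mot_R\to\Sp$ be the colimit preserving functor corresponding to $G$. The functor corresponding to $\K(B\ot-)$ is $V\mapsto\Hom(\I,U(B)\ot V)$. By Theorem \ref{thm monoidal} and \ref{M2}, it is equivalent to $\colim_n\Hom(U(A_n),-)$. The Yoneda lemma for exact functors then gives
\[
\Nat(\K(B\ot-),G)\simeq\lim_n\overline G(U(A_n))=\lim_nG(A_n).\qedhere
\]
\end{proof}

Under a connectivity hypothesis the completion disappears.

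\begin{cor}\label{cor connective}
In Theorem \ref{thm K}, suppose that $R$ and $A$ are connective and that the fiber $I$ of $A\to A_0$ is $1$-connective. Then the Koszul pairing induces an equivalence
\[
\K(A\ot E)\xrightarrow{\ \simeq\ }\KK_R(B,E)
\]
for every connective algebra $E$.
\end{cor}

\begin{proof}
The fiber of $A\ot E\to A_n\ot E$ is $I^{n+1}\ot E$, which is $(n+1)$-connective. By \ref{M3}, the map $\K(A\ot E)\to\lim_n\K(A_n\ot E)$ is an equivalence. We conclude by Theorem \ref{thm K}\ref{K homology} and the last statement of Theorem \ref{thm monoidal}.
\end{proof}

\begin{ex}\label{ex group ring}
Let $X$ be a connected finite complex. Modules over $\sph[\Omega X]$ are local systems of spectra on $X$, and bimodules are local systems on $X\times X$. The diagonal bimodule is the left Kan extension of the constant system $\sph$ along the diagonal. The constant system is compact because $X$ is finite, and left Kan extension preserves compact objects. Hence $\sph[\Omega X]$ is smooth. The endomorphism ring of the constant system is $DX$.
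\end{ex}

\begin{cor}\label{cor spaces}
Let $X$ be a connected finite complex with finite fundamental group $\pi$, and let $B_X=\End_{\sph[\Omega X]}(\sph[\pi])$. For every connective ring spectrum $E$, the Koszul pairing induces an equivalence
\[
\K(E[\Omega X])\simeq\KK_\sph(B_X,E).
\]
If $X$ is simply connected, then $B_X=DX$.
\end{cor}

\begin{proof}
The algebra $\sph[\pi]$ is proper, and $\sph[\Omega X]\to\sph[\pi]$ has $1$-connective fiber. Apply Example \ref{ex group ring} and Corollary \ref{cor connective}.
\end{proof}

\begin{rem}\label{rem naive}
In general one cannot replace motives by modules over the $K$-theory of the base. Let $k$ be a field and let $X$ be a simply connected finite complex. The category $\Perf(C^*(X;k))\simeq\Rep_{k[\Omega X]}$ has a bounded $t$-structure whose heart consists of the finite dimensional vector spaces. Hence $\K(C^*(X;k))\simeq\K(k)$ by \cite{Barwick, AGH}, and the $\K(k)$-linear dual of this spectrum is again $\K(k)$. On the other hand, for $X=S^3$ the fiber of $\K(k[\Omega X])\to\K(k)$ has $\pi_3\cong k$ by \cite{Wal}.
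\end{rem}

\section{Algebras of Finite Type over a Field}\label{sec finite type}

In this section $R=k$ is a perfect field, and we write $\Db(A)=\Rep_A=\Perf(A)^*$. We say that an algebra or a module is of \emph{finite type} if each of its homotopy groups is finite dimensional.

\begin{thm}\label{thm finite type}
Let $A$ be a connective $k$-algebra of finite type. For every connective $k$-algebra $E$, the evaluation pairing induces an equivalence
\[
\alpha_A\colon\K(A\ot E)\xrightarrow{\ \simeq\ }\KK_k(\Db(A),E).
\]
\end{thm}

When $A$ is not smooth, the category $\Db(A)$ need not be proper, and the argument of Section \ref{sec categories} does not apply to it. Instead we present $\Perf(A)$ as the kernel of a localization between two smooth algebras, and we show that the dual sequence is again exact. We start with the smooth case.

\begin{lem}\label{lem smooth case}
Theorem \ref{thm finite type} holds when $A$ is smooth.
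\end{lem}

\begin{proof}
Apply Corollary \ref{cor connective} to $A\to A_0=\pi_0A$. By Corollary \ref{cor trace class}, the category $\T$ contains every finite dimensional $\pi_0A$-module. Postnikov towers then show that $\T=\Db(A)$.
\end{proof}

\subsection{An Auslander Algebra}

\begin{lem}\label{lem auslander}
Let $A$ be a proper connective $k$-algebra. There are a smooth, proper and connective algebra $\Gamma$ and an idempotent $e$ in $\pi_0\Gamma$ such that $\End_\Gamma(e\Gamma)\simeq A$.
\end{lem}

\begin{proof}
We first find an algebra $\bA$ in $\Fil$ with the following properties: it lies in $\Fil_{\leq N}$ for some $N$, we have $F^0\bA\simeq A$, each $F^i\bA$ is connective and perfect over $k$, and $S=\gr^0\bA$ is discrete and semisimple.

By a theorem of Raedschelders and Stevenson \cite{RS}, a proper connective dg algebra over $k$ is quasi-isomorphic to a finite dimensional dg algebra. Let $\Lambda$ be such a model of $A$. Passing to its connective truncation, we may assume that $\Lambda$ is concentrated in nonnegative homological degrees. Following \cite{Orlov}, put
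\[
\mathfrak r=\rad(\Lambda_0)\oplus\{x\in\Lambda_1 : dx\in\rad(\Lambda_0)\}\oplus\Lambda_{\geq2}.
\]
This is a nilpotent dg ideal. The quotient $\Lambda/\mathfrak r$ is quasi-isomorphic to the semisimple algebra $\Lambda_0/(\rad(\Lambda_0)+d\Lambda_1)$. The powers of $\mathfrak r$ give the required filtration $\bA$.

Let $\mathcal M$ be the category of right $\bA$-modules that lie in $\Fil_{\leq N}$, and put $P_i=q_N(k(i)\ot\bA)$ for $0\leq i\leq N$. Then $\Hom_{\mathcal M}(P_i,M)\simeq F^iM$, so the $P_i$ are compact generators of $\mathcal M$. Hence $\mathcal M$ is the category of right modules over $\Gamma=\End(\bigoplus_iP_i)$. The spectrum $\Hom(P_j,P_i)=F^jP_i$ is the cofiber of
\[
F^{N+1-i}\bA\longrightarrow F^{\max(j-i,0)}\bA ,
\]
so $\Gamma$ is proper and connective. Let $e$ be the projection onto $P_0=\bA$. Then $\End_\Gamma(e\Gamma)\simeq A$.

It remains to show that $\Gamma$ is smooth. The internal endomorphism algebra of an object $W(j)$ of $\Fil$ lies in $\Fil_{\leq0}$. So any action of $\bA$ on $W(j)$ factors through $q_0\bA=S(0)$. If $W$ is perfect over $k$, such a module lies in the thick subcategory generated by $S(j)$, because $S$ is semisimple.

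Now let $M$ be an object of $\mathcal M$ whose terms are perfect over $k$. It is a finite extension of the modules $(\gr^jM)(j)$. It therefore lies in the thick subcategory generated by those $S(j)$ for which $\gr^jM\neq0$. Apply this to the first term of the cofiber sequence
\[
(P_i)_{>i}\longrightarrow P_i\longrightarrow S(i).
\]
By descending induction on $i$, every $S(i)$ is compact. Consequently every right $\Gamma$-module that is perfect over $k$ is perfect over $\Gamma$.

Let $\overline\Gamma=\pi_0\Gamma/\rad$. Since $k$ is perfect, $\overline\Gamma\ot\overline\Gamma^{\op}$ is the semisimple quotient of $\pi_0(\Gamma\ot\Gamma^\op)$. The cells in a minimal projective resolution of the bimodule $\Gamma$ are therefore counted by the homotopy groups of
\[
(\overline\Gamma\ot\overline\Gamma^\op)\ot_{\Gamma\ot\Gamma^\op}\Gamma\simeq\overline\Gamma\ot_\Gamma\overline\Gamma .
\]
These have finite total dimension, as $\overline\Gamma$ is a perfect right $\Gamma$-module. So the resolution is finite and $\Gamma$ is smooth.
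\end{proof}

\subsection{Two Localization Sequences}
Let $A$, $\Gamma$ and $e$ be as in Lemma \ref{lem auslander}. Killing the compact object $e\Gamma$ is a finite localization of $\Gamma$-modules. It gives an exact sequence in $\Cat_k$
\begin{equation}\label{eq perf sequence}
\Perf(A)\longrightarrow\Perf(\Gamma)\longrightarrow\Perf(Q).
\end{equation}
Here $\Gamma\to Q$ is a map of algebras with fiber $\Gamma e\ot_Ae\Gamma$, and $Q\ot_\Gamma Q\simeq Q$. The bar construction shows that $Q$ is connective and of finite type. It is also smooth, because the bimodule $Q\simeq Q\ot_\Gamma\Gamma\ot_\Gamma Q$ is obtained from $\Gamma$ by extension of scalars.

\begin{lem}\label{lem dual sequence}
The sequence $\Db(Q)\to\Db(\Gamma)\to\Db(A)$ dual to \eqref{eq perf sequence} is exact.
\end{lem}

\begin{proof}
The second functor is $M\mapsto eM$, which is $t$-exact. By the universal property of the quotient in \eqref{eq perf sequence}, the first functor is the inclusion of its kernel. On all modules, $M\mapsto eM$ has the left adjoint $j=\Gamma e\ot_A-$, and $e\,jN\simeq N$.

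For $N$ in $\Db(A)$, the module $jN$ is bounded below and of finite type. So $\tau_{\leq n}jN$ lies in $\Db(\Gamma)$, and $e\,\tau_{\leq n}jN\simeq N$ for large $n$. This proves essential surjectivity.

Let $M$ be in $\Db(\Gamma)$ and put $M_n=\tau_{\leq n}j(eM)$. For large $n$ the counit factors through compatible maps $M_n\to M$, which become equivalences after applying $e$. These maps are thus invertible in the Verdier quotient $\mathcal Q=\Db(\Gamma)/\Db(Q)$. Every $M'$ in $\Db(\Gamma)$ is bounded above, so
\[
\colim_n\Hom_\Gamma(M_n,M')\simeq\Hom_\Gamma(j(eM),M')\simeq\Hom_A(eM,eM').
\]
Mapping spectra in $\mathcal Q$ are filtered colimits over the maps $Z\to M'$ with $Z$ in $\Db(Q)$ \cite[Theorem I.3.3]{NS}. Since $eZ=0$, we obtain
\begin{align*}
\Hom_{\mathcal Q}(M,M')&\simeq\colim_n\Hom_{\mathcal Q}(M_n,M')\\
&\simeq\colim_{Z\to M'}\,\colim_n\Hom_\Gamma(M_n,M'/Z)\simeq\Hom_A(eM,eM').
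\end{align*}
Hence $\mathcal Q\to\Db(A)$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm finite type}]
Suppose first that $A$ is proper. By \eqref{eq perf sequence}, Lemma \ref{lem dual sequence} and the naturality of $\alpha$, there is a map of fiber sequences
\[
\begin{tikzcd}
\K(A\ot E)\ar{r}\ar{d}{\alpha_A}&\K(\Gamma\ot E)\ar{r}\ar{d}{\alpha_\Gamma}&\K(Q\ot E)\ar{d}{\alpha_Q}\\
\KK_k(\Db(A),E)\ar{r}&\KK_k(\Db(\Gamma),E)\ar{r}&\KK_k(\Db(Q),E).
\end{tikzcd}
\]
The maps $\alpha_\Gamma$ and $\alpha_Q$ are equivalences by Lemma \ref{lem smooth case}. Therefore so is $\alpha_A$.

In general, each truncation $\tau_{\leq n}A$ is proper, and $\K(A\ot E)\simeq\lim_n\K(\tau_{\leq n}A\ot E)$ by \ref{M3}. Since $U$ preserves filtered colimits, it suffices to show that
\[
\colim_n\Db(\tau_{\leq n}A)\longrightarrow\Db(A)
\]
is an equivalence. Let $M$ and $N$ be in $\Db(\tau_{\leq n}A)$. The connectivity of the fiber of $\tau_{\leq m}A\ot_AM\to M$ tends to infinity with $m$, and $N$ is bounded above. Hence $\Hom_{\tau_{\leq m}A}(M,N)\to\Hom_A(M,N)$ is an isomorphism on any given homotopy group for large $m$. The functor is thus fully faithful. Its image contains the finite dimensional $\pi_0A$-modules, which generate $\Db(A)$.
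\end{proof}

\begin{ex}
Let $X$ be a simply connected space of finite type. The category $\Db(k[\Omega X])$ is generated by $k$, whose endomorphism algebra is $C^*(X;k)$. Hence
\[
\K(k[\Omega X])\simeq\KK_k(C^*(X;k),k).
\]
In the same way, if $G$ is a finite $p$-group and $k$ has characteristic $p$, then
\[
\K(k[G])\simeq\KK_k(C^*(BG;k),k).
\]
\end{ex}

\section{Applications to Topological CoHochschild Homology}\label{sec coalgebras}

In this section $R=\sph$. Recall that $\THH$ is a symmetric monoidal finitary localizing invariant with values in the $\infty$-category $\CycSp$ of cyclotomic spectra, and that $\TC=\Hom_{\CycSp}(\sph,\THH(-))$; see \cite{BGT2, NS, AMR}. By \ref{M1} we obtain symmetric monoidal colimit preserving functors
\begin{equation}\label{eq realizations}
\Mot_\sph\longrightarrow\CycSp\longrightarrow\Sp .
\end{equation}
On maps out of the unit, they induce the usual traces $\K\to\TC\to\THH$ \cite{BGT2}.

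Linear duality is an anti-equivalence between proper algebras and dualizable coalgebras \cite[Section 3]{BP}. This allows the following definition.

\begin{defi}
For a dualizable coalgebra $C$ in spectra, the \emph{trace maps}
\[
\coK(C)\longrightarrow\coTC(C)\longrightarrow\THH(C^\vee)^\vee\simeq\coTHH(C)
\]
are obtained by applying \eqref{eq realizations} to $\coK(C)=\Hom(U(C^\vee),\I)$. The last equivalence is \eqref{eq BP}.
\end{defi}

Let $A$ be a smooth algebra with an augmentation $A\to A_0=\sph$. By Lemma \ref{lem smooth}\ref{smooth perfect}, the algebra $B=\End_A(\sph)$ is proper. We call $C=B^\vee$ the \emph{Koszul dual coalgebra} of $A$. For $A=\sph[\Omega X]$ as in Example \ref{ex group ring}, it is $\Sigma^\infty_+X$.

\begin{thm}\label{thm coalgebras}
Let $A$ be a smooth connective augmented ring spectrum with Koszul dual coalgebra $C$.
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
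\item\label{co cyclotomic} The underlying spectrum of the internal dual $[\THH(C^\vee),\sph]$ in $\CycSp$ is $\coTHH(C)$. For this cyclotomic structure, $\Hom_{\CycSp}(\sph,\coTHH(C))\simeq\coTC(C)$.
\item\label{co nat} There is an equivalence $\coTHH(C)\simeq\Nat(\K(C^\vee\ot-),\THH)$.
\item\label{co DGM} The counit of $C$ induces a pullback square
\[
\begin{tikzcd}
\coK(C)\ar{r}\ar{d}&\coTC(C)\ar{d}\\
\K(\sph)\ar{r}&\TC(\sph).
\end{tikzcd}
\]
\item\label{co compare} If the augmentation ideal is $1$-connective, then the trace maps of $C$ are equivalent to $\K(A)\to\TC(A)\to\THH(A)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm monoidal} with $V=\I$ in each of the three categories of \eqref{eq realizations}. By the compatibility noted after \eqref{eq alpha beta}, this identifies the trace maps of $C$ with
\begin{equation}\label{eq continuous trace}
\lim_n\K(A_n)\longrightarrow\lim_n\TC(A_n)\longrightarrow\lim_n\THH(A_n).
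\end{equation}
It also identifies $[\THH(C^\vee),\sph]$ with the limit of the tower $\THH(A_n)$ in $\CycSp$.

For \ref{co cyclotomic}, we must show that this limit is computed in spectra. The augmentation ideal $I$ is connective, so each $A_n$ and each $\THH(A_n)$ is connective. The functor $(-)^{hC_p}$ preserves limits. The functor $(-)_{hC_p}$ preserves limits of towers of connective spectra, because $BC_p$ has finite skeleta. Hence $(-)^{tC_p}$ preserves the limit in question for every prime $p$. The claim now follows from the description of $\CycSp$ as a lax equalizer \cite[Section II.1]{NS}. The formula for $\coTC(C)$ holds by adjunction.

Part \ref{co nat} follows from \eqref{eq continuous trace} and Theorem \ref{thm K}\ref{K nat}.

For \ref{co DGM}, we use the Dundas--Goodwillie--McCarthy theorem \cite{DGM}. It states that the fiber of $\K\to\TC$ inverts every map of connective ring spectra that is surjective on $\pi_0$ with nilpotent kernel. By Theorem \ref{thm tower}\ref{tower layers} we have $\pi_0A_n=\pi_0A/(\pi_0I)^{n+1}$, so the theorem applies to $A_n\to\sph$. We then pass to the limit over $n$. The projection onto the term $n=0$ is dual to $\T_0\to\T$. This functor is induced by the unit of $C^\vee$, that is, by the counit of $C$.

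For \ref{co compare}, the fiber of $A\to A_n$ is $(n+1)$-connective, and hence so is the fiber of $\THH(A)\to\THH(A_n)$. Thus $\THH(A)\simeq\lim_n\THH(A_n)$ in spectra, and also in $\CycSp$ by the proof of \ref{co cyclotomic}. It follows that $\TC(A)\simeq\lim_n\TC(A_n)$. The corresponding statement for $K$-theory is \ref{M3}. We conclude by \eqref{eq continuous trace}.
\end{proof}

\end{document}
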